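\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbb E}\nolimits}\newcommand{\PP}{\mathbb P}
\newcommand{\OK}{\mathcal O_K}\newcommand{\Nrm}{\mathbf N}
\newcommand{\idp}{\mathfrak p}\newcommand{\idd}{\mathfrak d}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\bn}{\mathbf n}
\newcommand{\LF}{\mathrm{LF}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}

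\begin{document}
\title{Prime $k$-tuples in number rings with many units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ we prove Dickson's prime $k$-tuples conjecture in the ring of
integers of every number field containing a certain number field $K_k$.
We also prove it in $\Z[1/B!]$, and in $\OK[1/B!]$ for every number field $K$,
once $B$ is large in terms of $k$.
By the same method, every subset of the rational primes of positive relative
density contains infinitely many $k$-term arithmetic progressions whose common
differences have bounded prime factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dickson \cite{Dickson} conjectured that if distinct integers $e_1,\dots,e_k$
miss a residue class modulo every prime, then
\begin{equation}\label{eq:tuple}
 t+e_1,\ \dots,\ t+e_k
\end{equation}
are all prime for infinitely many $t$. Hardy and Littlewood \cite{HL} predicted
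the number of such $t$, and Gross and Smith \cite{GS} extended the prediction to
number fields. The question makes sense in every ring $R=\OK[S^{-1}]$, where $K$
is a number field and $S$ is a finite, possibly empty, set of prime ideals.

Two approximations to the conjecture are known. The Maynard--Tao sieve
\cite{Maynard}, carried over to number fields by Castillo, Hall, Lemke Oliver,
Pollack and Thompson \cite{CHLPT}, makes $\gg\log k$ of the elements
\eqref{eq:tuple} prime, without saying which ones. The theorem of
Green--Tao--Ziegler \cite{GT,GTlinear,GTZ}, extended to $\OK$ and $\OK[S^{-1}]$ by
Kai \cite[Theorems 12.1, 13.1]{Kai}, produces $k$ primes at the price of a second
variable:
\begin{equation}\label{eq:two}
 x+de_1,\ \dots,\ x+de_k .
\end{equation}
The later work of Green--Sawhney \cite{GSa} and Achenjang--Woo \cite{AW} also
needs two variables. (For the twin prime problem over $\mathbb F_q[T]$, see
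Sawin--Shusterman \cite{SS}.)

If $d$ in \eqref{eq:two} is a \emph{unit}, then $t=x/d$ solves the original
problem. But a box of side $N$ contains only $(\log N)^{O(1)}$ units, far too few
to be seen by Kai's theorem. Tao--Ziegler \cite{TZ} and Shao \cite{Shao} can
confine $d$ to a set of polylogarithmic size, provided that set is an interval.

In this paper we show that $d$ can be taken to be a unit if the ring satisfies
one finite condition depending only on $k$.

\begin{theorem}[prime $k$-tuples]\label{thm:main}
For every $k\ge2$ there is a non-constant monic polynomial $F_k\in\Z[T]$ with the
following property. Let $R=\OK[S^{-1}]$, and suppose that
$F_k(\theta)\in R^\times$ for some $\theta\in\OK$. Then for any distinct
$e_1,\dots,e_k\in R$ there are infinitely many $t\in R$ such that
$t+e_1,\dots,t+e_k$ are all prime elements of $R$.

More precisely, for all large $X$, the number of prime ideals of norm $\le X$ that
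have the form $(t+e_1)R$ with such a $t$ is $\gg_{R,e_1,\dots,e_k}X/\log X$.
\end{theorem}

No admissibility condition appears because the hypothesis forces the residue
fields of $R$ to be large. For $k\ge3$, we know of no earlier example of a ring
$\OK[S^{-1}]$ in which the conjecture holds for all $k$-tuples.

If $S$ may be chosen freely, there is a density version. A positive integer is
\emph{$B$-smooth} if its prime factors are $\le B$. Relative densities are measured
on the cubes $[-N,N]^{[K:\Q]}$ for a fixed $\Z$-basis of $\OK$.

\begin{theorem}[smooth common differences]\label{thm:dense}
Let $K$ be a number field, let $e_1,\dots,e_k\in\OK$ be distinct and let
$\alpha>0$. There is $B$ such that every set of prime elements of $\OK$ of upper
relative density $\ge\alpha$ contains infinitely many patterns \eqref{eq:two} in
which $d$ is a positive $B$-smooth integer.
\end{theorem}

For $K=\Q$, this says that the common difference in the Green--Tao theorem can be
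taken from a finitely generated multiplicative semigroup.

We prove no asymptotic formula, and the conjecture over $\Z$ itself is not covered.
The polynomial $F_k$ and the number $B$ come from a compactness argument, and we
give no bounds for them.

\subsection{Applications}

\subsubsection{Rings of integers}
Let $\theta$ be a root of $F_k-1$, put $K_k=\Q(\theta)$ and take
$S=\varnothing$.

\begin{corollary}
For every $k$ there is a number field $K_k$ such that, for every number field
$K\supset K_k$ and any distinct $e_1,\dots,e_k\in\OK$, the elements
\eqref{eq:tuple} are simultaneously prime for infinitely many $t\in\OK$.
\end{corollary}

For example, every number field has a finite extension whose ring of integers
contains infinitely many runs $t+1,t+2,\dots,t+k$ of prime elements.

\subsubsection{Systems of infinite complexity}
Now let $\theta$ be a rational integer with $F_k(\theta)\ne0$, and put
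$B(k)=|F_k(\theta)|$.

\begin{corollary}\label{cor:S}
For every number field $K$ and every $B\ge B(k)$, the prime $k$-tuples conjecture
holds in $\OK[1/B!]$. In particular it holds in $\Z[1/B!]$.
\end{corollary}

The qualitative content of \cite[Theorem 13.1]{Kai} for $\OK$-linear systems
therefore survives, for large $S$, with no independence assumption on the linear
parts.

\begin{corollary}
Let $\psi_1,\dots,\psi_k\in\OK[X_1,\dots,X_m]$ be pairwise non-proportional
polynomials of degree $1$. There is a finite set $S$ such that the points of
$\OK[S^{-1}]^m$ at which all $\psi_i$ take prime values are Zariski dense.
\end{corollary}

\begin{proof}
Choose $\mathbf w\in\OK^m$ at which the linear parts take non-zero values $a_i$,
and invert $B(k)!\prod a_i$. For $\mathbf x\in\OK^m$ outside finitely many
hyperplanes, the elements $e_i=\psi_i(\mathbf x)/a_i$ are distinct. Since
$\psi_i(\mathbf x+t\mathbf w)=a_i(t+e_i)$, Theorem \ref{thm:main} gives infinitely
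many solutions on the line through $\mathbf x$ in direction $\mathbf w$. Hence the
Zariski closure contains all such $\mathbf x$.
\end{proof}

\subsection{Notation and conventions}
We write $n_K=[K:\Q]$ and $\Nrm$ for the absolute norm. The letter $\idp$ denotes a
non-zero prime ideal. Functions are real-valued, and $L^2$-norms are taken with
respect to probability measures. Except in \S\ref{sec:removal}, random variables
take finitely many values. Inside an expectation, $y$ is uniform in the finite
group $G$ and independent of everything else.

\section{Outline of proof}

We look for the pattern \eqref{eq:two} with $d$ proportional to $v\,P(\theta)$.
Here $v$ is a random unit taking a large power of $\log N$ values, and $P$ belongs
to a bounded set of monic polynomials. The average over $v$ compensates for the
sparseness of the primes. The factor $P(\theta)$ supplies the additive structure
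needed for recurrence.

\subsection{The von Neumann inequality}
Let $\nu$ be a sieve majorant of the primes. In \S\ref{sec:CS} we show that
$\nu-1$ is negligible in every pattern with common difference $v$, provided $\nu$
satisfies a linear forms condition whose order depends only on the length of the
pattern. This step uses no additive structure on the set of differences. For
patterns of length three it resembles Chung's argument for finding $8$-cycles in
subgraphs of the hypercube \cite{Chung}.

\subsection{Approximate consistency}
The dense model method of \cite{GT} would now require $\nu-1$ to be orthogonal to
long products of dual functions. Here that is circular. Longer products need a
sieve of lower level, so the primes have smaller relative density, so still longer
products are needed.

We instead keep $\nu$ at a fixed level and dominate it by auxiliary sieves
$\nu^\flat$ of lower level. The Brun--Hooley sieve \cite{FH} permits this
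(\S\ref{sec:sieve}). In \S\ref{sec:consistency} we deduce that $\nu-1$ is
negligible in patterns of \emph{any} length, as long as their complexity is bounded.
One ingredient is the densification of Conlon--Fox--Zhao \cite{CFZ}. As a result,
the correlations of the weighted primes behave, on systems of bounded complexity,
like the finite-dimensional distributions of a random set of positive density.

\subsection{Removal}
In \S\ref{sec:removal} we prove a multiple recurrence theorem for such approximate
random sets. We use the hypergraph encoding of corners \cite{Solymosi}, an
infinitary framework in the spirit of Tao \cite{Tao} and Austin \cite{Austin}, and
the Lebesgue density argument of Elek--Szegedy \cite{ES}. The common difference can
be taken from any F{\o}lner sequence, and $\Z[T]$ has a F{\o}lner sequence made of
monic polynomials. The proofs are completed in \S\ref{sec:proof}.

\section{A von Neumann inequality for arbitrary patterns}\label{sec:CS}

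Let $G$ be a finite abelian group and $Y=(Y_0,\dots,Y_m)$ a random element of
$G^{m+1}$, with independent copies $Y^{(1)},Y^{(2)},\dots$. For a word
$a\in\{0,\dots,m\}^r$ put $Y_a=\sum_{p=1}^rY^{(p)}_{a_p}$.

\begin{proposition}\label{prop:CS}
Let $\rho_0,\dots,\rho_m\colon G\to\R_{\ge0}$ and $0<\eps\le1$. Suppose that
\begin{equation}\label{eq:words}
 \Bigl|\E\prod_{a\in\mathcal W}\rho_{i(a)}(y+Y_a)-1\Bigr|\le\eps
\end{equation}
for all $r\le2^m$, all sets $\mathcal W$ of words of length $r$, and all maps
$i\colon\mathcal W\to\{0,\dots,m\}$. Then for any functions $|h_i|\le\rho_i$,
\[
 \E\,(\rho_0-1)(y+Y_0)\prod_{i=1}^mh_i(y+Y_i)\ll_m\eps^{2^{-2^m}} .
\]
\end{proposition}

\begin{proof}
Consider expressions $I=\E\prod_{a\in\mathcal W}g_a(y+Y_a)$, where each $g_a$ is
$\rho_0-1$, some $h_j$, or some $\rho_j$. The given expression is of this kind, with
$r=1$.

Fix a position $p$ and a letter $i$ such that no factor $\rho_0-1$ has $a_p=i$.
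Substitute $y\mapsto y-Y_i^{(p)}$. The factors with $a_p=i$ then do not depend on
$Y^{(p)}$. Let $\Pi_1$ be the product of their majorants $\rho_j$, and let $\Pi_2$
be the product of the other factors. By Cauchy--Schwarz and \eqref{eq:words},
\[
 I^2\le 2\,\E\,\Pi_1\,(\E_{Y^{(p)}}\Pi_2)^2=:2I'.
\]
Expand the square with a new copy $Y^{(p')}$ and substitute
$y\mapsto y+Y_i^{(p)}+Y_i^{(p')}$. Then $I'$ is an expression of the same kind, with
one more position:
\begin{itemize}
\item a factor with $a_p=i$ is replaced by its majorant, with letters $(i,i)$ at
$(p,p')$;
\item a factor with $a_p=j\ne i$ is replaced by two copies of itself, with letters
$(j,i)$ and $(i,j)$ at $(p,p')$.
\end{itemize}
The other letters are unchanged, so the new words are again distinct.

We perform $m$ rounds. In round $i$ we apply this operation with the letter $i$
to each of the $2^{i-1}$ positions present at the start of the round. It is allowed,
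because the factors $\rho_0-1$ have letters $<i$ at the positions not yet treated in
that round. The word of a factor $h_j$ always contains the letter $j$, so no factor
$h_i$ survives round $i$.

After these $2^m-1$ operations, only factors $\rho_j$ and at least one factor
$\rho_0-1$ remain. Expanding the latter and using \eqref{eq:words}, we find that the
final expression is $O_m(\eps)$.
\end{proof}

Until the end of \S\ref{sec:consistency}, let $G$ be a finite $\OK$-module, $s$ a
random element of $\OK$, and $\cL\subset\OK$ a finite set.

\begin{definition}[linear forms condition]
A family $\nu=(\nu_\ell)_{\ell\in\cL}$ of functions $G\to\R_{\ge0}$ satisfies
$\LF(M,\eps)$ if
\[
 \Bigl|\E\prod_{a=1}^{M'}\nu_{\ell_a}(y+\mathbf c_a\cdot\mathbf s)-1\Bigr|\le\eps
\]
for all $M'\le M$, all $\ell_a\in\cL$ and all distinct
$\mathbf c_1,\dots,\mathbf c_{M'}\in\cL^M$. Here $\mathbf s$ consists of $M$
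independent copies of $s$.
\end{definition}

Shorter vectors $\mathbf c_a$ are covered by padding them with a common entry. The
estimate remains true if some factors $\nu_\ell$ are replaced by $(1+\nu_\ell)/2$.

A \emph{dual function of order $\le m$ based at $\ell\in\cL$} is a function
\[
 \cD(y)=\E_s\prod_{\ell'\in Z}h_{\ell'}\bigl(y+(\ell'-\ell)s\bigr),
 \qquad Z\subset\cL\setminus\{\ell\},\quad |Z|\le m .
\]
It is \emph{dominated by $\nu$} if $|h_{\ell'}|\le1+\nu_{\ell'}$ for all $\ell'$.
The case $Z=\varnothing$ gives the constant $1$. Put $M(m)=(2m+1)^{2^{2m}}$.

\begin{corollary}\label{cor:dual}
Suppose $\nu$ satisfies $\LF(M(m),\eps)$. Let $\cD,\cD'$ be dual functions of order
$\le m$, based at $\ell$ and dominated by $\nu$. Then
$\E(\nu_\ell-1)\cD\cD'\to0$ as $\eps\to0$, at a rate depending only on $m$.
\end{corollary}

\begin{proof}
Let $s'$ be an independent copy of $s$. Apply Proposition \ref{prop:CS} to the
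vector with entries $Y_0=0$, $(\ell'-\ell)s$ for $\ell'\in Z$, and
$(\ell'-\ell)s'$ for $\ell'\in Z'$. Use the weights $\rho_0=\nu_\ell$ and
$(1+\nu_{\ell'})/2$. Distinct words give distinct linear forms in the copies of
$s,s'$. After a translation of $y$ their coefficients lie in $\cL$, so
\eqref{eq:words} holds.
\end{proof}

\section{Long patterns of bounded complexity}\label{sec:consistency}

Fix $q\ge1$. Let $\cN=\cN_1\times\dots\times\cN_q$ be a product of finite sets and
let $\bn=(n_1,\dots,n_q)$ be uniform in $\cN$. We say that maps $z_0,\dots,z_m$ from
$\cN$ to some set are in \emph{$q$-normal form of size $\ge H$} if
\begin{itemize}
\item $|\cN_j|\ge H$ for all $j$;
\item $z_0$ is injective in each variable when the others are fixed;
\item each $z_a$ with $a\ge1$ is independent of some variable $n_{j(a)}$.
\end{itemize}
Let $1_*(\bn)$ be the indicator of the event that $z_0(\bn),\dots,z_m(\bn)$ are
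distinct.

The point of the next result is that the order required of $\nu$ does not depend
on $m$.

\begin{proposition}\label{prop:long}
Given $q,m,\Delta\ge1$ and $\eta>0$, there are $H$ and $\eps>0$ with the following
property. Suppose that $\nu$ satisfies $\LF(M(2^q),\eps)$, that $\nu^\flat$ satisfies
$\LF(M(m+2^q),\eps)$, and that $\nu_\ell\le\Delta\nu^\flat_\ell$ for all $\ell$. Let
$z_0,\dots,z_m\colon\cN\to\cL$ be in $q$-normal form of size $\ge H$. Then for any
functions $|h_{a,\ell}|\le\nu_\ell$,
\[
 \Bigl|\E_{\bn,y,s}\,1_*\cdot(\nu_{z_0}-1)(y+z_0s)
 \prod_{a=1}^mh_{a,z_a}(y+z_as)\Bigr|\le\eta .
\]
\end{proposition}

\subsection{Approximation by cubes}
For $\omega\in\{0,1\}^j$, let $\bn^\omega$ be obtained from $\bn$ by replacing $n_l$
by an independent copy $n'_l$ whenever $\omega_l=1$.

\begin{lemma}\label{lem:cube}
For $\tau>0$ there is $C=C(q,\tau)$ with the following property. For
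$1\le l\le q$ let $F_l(y,s,\bn)$ be bounded by $1$ and independent of $n_l$, and put
\[
 \cD_0(y,\bn)=\E_s\prod_{l=1}^qF_l(y-z_0(\bn)s,s,\bn).
\]
Then $\|\cD_0-C\cD_q\|_{L^2(G\times\cN)}\le\tau$ for a function of the form
\[
 \cD_q(y,\bn)=\E_{s,\bn'}\prod_{0\ne\omega\in\{0,1\}^q}
 b_\omega\bigl(y+(z_0(\bn^\omega)-z_0(\bn))s,\bn,\bn'\bigr),\qquad|b_\omega|\le1 .
\]
\end{lemma}

\begin{proof}
For $g$ on $G\times\cN$ put $g^\sharp(y,s,\bn)=g(y+z_0(\bn)s,\bn)$. Say that $\cD$
has \emph{level $j$} if, for all $g$,
\[
 \langle g,\cD\rangle=\E\,g^\sharp
 \prod_{0\ne\omega\in\{0,1\}^j}b_\omega(y+z_0(\bn^\omega)s,\bn,\bn')
 \prod_{l>j}F_l(y,s,\bn,\bn').
\]
Here $\bn'=(n'_1,\dots,n'_j)$, the functions $b_\omega,F_l$ are bounded by $1$, and
$F_l$ is independent of $n_l$. Thus $\cD_0$ has level $0$, and functions of level
$q$ have the required form.

Let $\cD$ have level $j<q$. Let $\Pi$ be the product of all the above factors except
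$g^\sharp$ and $F_{j+1}$, and define $Ug=\E_{n_{j+1}}(g^\sharp\Pi)$. Both $U$ and
$U^*$ are contractions for the $L^2$- and $L^\infty$-norms, and $\cD=U^*F_{j+1}$. If
$|b|\le1$, then $U^*Ub$ has level $j+1$, as one sees by expanding
$\langle Ug,Ub\rangle$.

For an integer $t\ge1$ put $b=\sum_{0\le i<t}(1-U^*U)^i\cD$. Then $|b|\le2^t$ and
\[
 \cD-U^*Ub=(1-U^*U)^tU^*F_{j+1}.
\]
By the spectral theorem, the right-hand side has $L^2$-norm at most
$\sup_{0\le x\le1}x^{1/2}(1-x)^t\le t^{-1/2}$. So $\cD$ is within $t^{-1/2}$ of
$2^t$ times a function of level $j+1$. Apply this $q$ times, choosing
$t_1,t_2,\dots$ successively so that $2^{t_1+\dots+t_j}t_{j+1}^{-1/2}\le\tau/q$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:long}}
Put $h_0(y,\bn)=\nu_{z_0(\bn)}(y)-1$, so that $|h_0|\le\Delta(1+\nu^\flat_{z_0})$.
For functions $h_a(y,\bn)$ independent of $n_{j(a)}$ ($1\le a\le m$), put
\[
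 \Lambda=\E\,1_*\prod_{a=0}^mh_a(y+z_as,\bn).
\]
Let $\sigma_p$ be the supremum of $|\Lambda|$ subject to $|h_a|\le1$ for
$1\le a\le p$ and $|h_a|\le1+\nu^\flat_{z_a}$ for $a>p$. It suffices to make
$\sigma_0\le\eta\Delta^{-m}$. Below, $o(1)$ tends to zero with $\eps$ at a rate
depending only on $q,m,\Delta,\tau$.

\emph{Step 1: densification.} We claim that for $1\le p\le m$,
\begin{equation}\label{eq:densify}
 \sigma_{p-1}^2\le6\cdot2^{m+1}\Delta\,\sigma_p+o(1).
\end{equation}
Take functions as in the definition of $\sigma_{p-1}$. Then $\Lambda=\E h_p\cD$,
where
\[
 \cD(y,\bn)=\E_{n_{j(p)}}1_*\,\E_s\prod_{a\ne p}h_a\bigl(y+(z_a-z_p)s,\bn\bigr).
\]
For fixed $\bn$, the function $\cD/\Delta$ is an average of zeros and of dual
functions of order $\le m$, based at $z_p$ and dominated by $\nu^\flat$. By
Cauchy--Schwarz and Corollary \ref{cor:dual},
\[
 \Lambda^2\le\E(1+\nu^\flat_{z_p})\cdot\E(1+\nu^\flat_{z_p})\cD^2
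 \le6\E\cD^2+o(1).
\]
Define $\widetilde\cD$ like $\cD$, but with $(1+\nu^\flat_{z_a})/2$ in place of each
$h_a$, and with the terms having $1_*=0$ replaced by $1$. Then
$|\cD|\le2^m\Delta\widetilde\cD$. The linear forms condition and Jensen's inequality
give $\E(\widetilde\cD-1)^2\le3\eps$, whence $\E\cD^21_{\widetilde\cD>2}=o(1)$.

The function $\cD1_{\widetilde\cD\le2}$ is bounded by $2^{m+1}\Delta$ and independent
of $n_{j(p)}$. Using it in place of $h_p$ shows that
$\E\cD^21_{\widetilde\cD\le2}\le2^{m+1}\Delta\sigma_p$. This proves
\eqref{eq:densify}.

\emph{Step 2: bounded functions.} Suppose $|h_a|\le1$ for all $a\ge1$. Group these
factors according to $j(a)$. Then $\Lambda=\E1_*h_0\cD_0$ with $\cD_0$ as in Lemma
\ref{lem:cube}. Take $C$ and $\cD_q$ from that lemma.

Let $\cD'_q$ be obtained from $\cD_q$ by discarding those $\bn'$ for which
$z_0(\bn^\omega)=z_0(\bn)$ for some $\omega\ne0$. Since $z_0$ is injective in each
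variable, $|\cD_q-\cD'_q|\le2^q/H$. Hence, if $H\ge2^qC/\tau$, the function
$\cE=1_*\cdot(\cD_0-C\cD'_q)$ satisfies $\|\cE\|_2\le2\tau$.

For fixed $\bn$, the function $\cD'_q$ is an average of zeros and of dual functions
of order $\le2^q$ based at $z_0$, with factors bounded by $1$. (Factors at equal
points are multiplied together.) Corollary \ref{cor:dual} for $\nu$ therefore gives
$\Lambda=\E h_0\cE+o(1)$.

Likewise, for fixed $\bn$, $\cE$ is a linear combination of such dual functions of
order $\le m+2^q$, whose coefficients have absolute sum $\le1+C$. Corollary
\ref{cor:dual} for $\nu^\flat$ gives
\[
 (\E h_0\cE)^2\le3\Delta^2\,\E(1+\nu^\flat_{z_0})\cE^2\le24\Delta^2\tau^2+o(1).
\]
Thus $\sigma_m\le5\Delta\tau+o(1)$. In view of \eqref{eq:densify}, it remains to
choose $\tau$ small, then $H$ large and $\eps$ small.\qed

\section{Multiple recurrence for approximate random sets}\label{sec:removal}

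\begin{definition}\label{def:process}
Let $\Gamma$ be a countable abelian group. A \emph{$q$-process of density
$\ge\alpha$} on $\Gamma$ is a family of non-negative measures $\lambda_Z$ on
$\{0,1\}^Z$, one for each finite $Z\subset\Gamma$, satisfying the following.
\begin{enumerate}
\item The mass of $\lambda_Z$ is bounded in terms of $|Z|$, and is $1$ if $|Z|\le1$.
\item $\lambda_{\{z\}}(1)\ge\alpha$ for all $z\in\Gamma$.
\item For all $m\ge1$ and $\eta>0$ there is $H$ such that
\[
 \Bigl|\E_\bn1_*\cdot\bigl(\lambda_{\{z_0,\dots,z_m\}}(\{0,1\}\times\{\xi\})
 -\lambda_{\{z_1,\dots,z_m\}}(\xi)\bigr)\Bigr|\le\eta
\]
for all $\xi\in\{0,1\}^m$ and all $z_0,\dots,z_m\colon\cN\to\Gamma$ in $q$-normal
form of size $\ge H$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:recurrence}
Let $A$ be a countably infinite abelian group with a F{\o}lner sequence $(\Phi_b)$.
Let $k\ge2$, and let $e_1,\dots,e_k\colon A\to\Gamma$ be homomorphisms such that
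$e_i-e_j$ is injective for $i\ne j$. Let $\lambda$ be a $(k-1)$-process of density
$\ge\alpha>0$. Then there are $z\in\Gamma$ and $d\in\bigcup_b\Phi_b$ with
\[
 \lambda_{\{z+e_1d,\dots,z+e_kd\}}(1,\dots,1)>0 .
\]
\end{theorem}

The proof occupies this section. Limits are taken along a fixed non-principal
ultrafilter. Averaging the translates of $\lambda$ along a F{\o}lner sequence of
$\Gamma$ preserves (1)--(3), and the conclusion for the average implies it for
$\lambda$. So we may assume that $\lambda$ is translation invariant.

\subsection{Two random hypergraphs}
Introduce variables $n_{j,a}\in A$ for $1\le j\le k$ and $a\ge0$. An \emph{edge}
consists of a type $i\in\{1,\dots,k\}$ and indices $(a_j)_{j\ne i}$. It \emph{uses}
the $k-1$ variables $n_{j,a_j}$, and its \emph{point} is
\[
 \sum_{j\ne i}(e_i-e_j)n_{j,a_j}\in\Gamma .
\]
Its \emph{zero set} is $\{j\ne i:a_j=0\}$. The $k$ edges all of whose indices vanish
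are the \emph{top edges}. With $d=\sum_jn_{j,0}$, their points are
$e_id-\sum_je_jn_{j,0}$.

For two distinct edges that are not both top edges, the difference of their points
depends injectively on some $n_{j,a}$ with $a\ge1$. Indeed, either one of them uses
such a variable and the other does not, or they share such a variable and have
different types.

Let $E$ be a finite set of edges, with indices $\le g$. Given values of the
variables, let $Z$ be the set of points of these edges. Marking each edge by the mark
of its point turns $\lambda_Z$ into a measure on $\{0,1\}^E$. Fix the variables
$n_{j,0}$. Average this measure over independent uniform $n_{j,a}\in\Phi_{b_a}$ for
$1\le a\le g$. Then take the limits in $b_1,b_2,\dots,b_g$, in that order. The result
does not depend on $g$.

Suppose $\sum_jc_j=0$, and add $c_j$ to $n_{j,a}$ for all $j,a$. This translates every
point by $-\sum e_jc_j$. By invariance and the F{\o}lner property, our limit measure
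depends on the $n_{j,0}$ only through $d=\sum n_{j,0}$. Call it $\mu_{E,d}$, and put
\[
 \PP_E=\lim_b\E_{d\in\Phi_b}\mu_{E,d},\qquad \PP'_E=\mu_{E,0}.
\]
We record two properties, valid for every $i$.
\begin{enumerate}
\item[(a)] $\PP_E$ can be computed by fixing $n_{j,0}$ ($j\ne i$) arbitrarily,
averaging over $n_{i,0}\in\Phi_b$, and taking the limit in $b$ after those in
$b_1,\dots,b_g$.
\item[(b)] If no edge of $E$ uses $n_{i,0}$, then $\mu_{E,d}$ is independent of $d$.
In particular $\PP_E=\PP'_E$.
\end{enumerate}

\begin{lemma}[consistency]
The $\PP_E$ are the marginals of a probability measure $\PP$ on the markings of all
edges. The $\PP'_E$, for $E$ containing the top edges, are the marginals of a
probability measure $\PP'$.
\end{lemma}

\begin{proof}
By (1), $\PP_\varnothing$ has mass $1$. So does $\PP'_E$ when $E$ is the set of top
edges, since these have a single point when $d=0$. By Kolmogorov's extension theorem,
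it suffices to check compatibility with the deletion of one edge $f\in E$, which in
the case of $\PP'$ is not a top edge.

For $\PP$, let $i$ be the type of $f$. Use (a), and also average the $n_{j,0}$
($j\ne i$) independently over a large finite set. Every other edge omits one of the
$k-1$ variables used by $f$. So, once the remaining variables are fixed, the points are
in $(k-1)$-normal form of arbitrarily large size, with $z_0$ the point of $f$. The
probability that two points coincide tends to zero in our limits. Now (1) and (3) give
the compatibility.

For $\PP'$, the edge $f$ uses some $n_{l,a}$ with $a\ge1$. Average the $n_{j,0}$
($j\ne l$) independently over a large finite set, and put
$n_{l,0}=-\sum_{j\ne l}n_{j,0}$. An edge that uses $n_{l,0}$ does not use $n_{l,a}$.
Hence the point of every other edge is again independent of some variable used by $f$.
We conclude as before, counting the common point of the top edges once.
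\end{proof}

For $J\subsetneq\{1,\dots,k\}$, let $X_J$ be the family of marks of the edges with
zero set exactly $J$. Put $X_{<J}=(X_{J'})_{J'\subsetneq J}$. By (b),
\begin{equation}\label{eq:samelaw}
 (X_J)_{J\not\ni i}\text{ has the same law under $\PP$ and $\PP'$, for each }i.
\end{equation}

\begin{lemma}[conditional independence]\label{lem:indep}
Under $\PP$, the variable $X_J$ is conditionally independent of
$(X_{J'})_{J'\not\supseteq J}$ given $X_{<J}$.
\end{lemma}

\begin{proof}
Call a function \emph{finitary} if it involves finitely many marks. Let $\phi$ be a
finitary function of $X_J$. Let $\Xi$ be a finitary function of
$(X_{J'})_{J'\not\supseteq J}$ with $|\Xi|\le1$. Put $\psi=\E(\phi\mid X_{<J})$. We
must show that $\E(\phi-\psi)\Xi=0$.

Choose a finitary function $\psi_0$ of $X_{<J}$ with $\|\psi-\psi_0\|_2\le\eta$. Let
$g$ bound all indices occurring in $\phi,\psi_0,\Xi$, and choose $i\notin J$. Rename
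$n_{i,0}$ as $n_{i,g+1}$, and rename $n_{j,0}$ as $n_{j,g+2}$ for the other
$j\notin J$. This does not affect $\phi$ or $\psi_0$. It turns $\Xi$ into a function
$\Xi^*$ of $X_{<J}$, since a zero set $J'$ becomes $J'\cap J$. We claim that
\[
 \E(\phi-\psi_0)\Xi=\E(\phi-\psi_0)\Xi^* .
\]
Compute the left-hand side by (a). The value does not depend on the $n_{j,0}$ with
$j\notin J\cup\{i\}$, so we may average these over $\Phi_{b'}$ and take a further
limit in $b'$. The resulting iterated limit is, by definition, the integral of
$(\phi-\psi_0)\Xi^*$ against $\mu_{E^*,d}$, where $E^*$ is the renamed set of edges. By
(b) this is the right-hand side.

As $\E(\phi-\psi)\Xi^*=0$, we obtain $|\E(\phi-\psi)\Xi|\le2\eta$. Let $\eta\to0$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:recurrence}}
Regard each $X_J$ as a real random variable through a Borel injection. Let $F_J$ be its
conditional distribution function given $X_{<J}$, computed under $\PP$. Adjoin to both
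probability spaces independent uniform variables $\zeta_J\in[0,1]$. On both spaces
define
\[
 \xi_J=(1-\zeta_J)F_J(X_J-)+\zeta_JF_J(X_J).
\]

Order the sets $J$ by non-decreasing size. By Lemma \ref{lem:indep}, under $\PP$ the
variable $\xi_J$ is uniform conditionally on all earlier $X_{J'},\zeta_{J'}$. So the
$\xi_J$ are independent and uniform under $\PP$. Moreover, $X_J$ is almost surely the
$\xi_J$-quantile of $F_J$. By induction there are Borel sets
$E_i\subset[0,1]^{\{J:\,i\notin J\}}$ such that, $\PP$-almost surely,
\begin{equation}\label{eq:top}
 \text{the top edge of type $i$ is marked $1$}\iff(\xi_J)_{J\not\ni i}\in E_i .
\end{equation}
By \eqref{eq:samelaw}, the equivalence \eqref{eq:top} also holds $\PP'$-almost surely,
and each family $(\xi_J)_{J\not\ni i}$ is uniformly distributed under $\PP'$.

Under $\PP'$ the top edges have a common point. By (2), they are all marked $1$ with
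probability $\ge\alpha$. The Lebesgue density theorem therefore provides a point
$\xi=(\xi_J)_J$ of the open unit cube whose $i$th projection is a density point of
$E_i$ for every $i$.

In a small cube centred at $\xi$, the inverse image of each $E_i$ has relative measure
$>1-1/k$. So the intersection of these inverse images has positive Lebesgue measure. By
\eqref{eq:top}, that measure is the $\PP$-probability that all top edges are marked
$1$, namely
\[
 \lim_b\E_{d\in\Phi_b}\lambda_{\{e_1d,\dots,e_kd\}}(1,\dots,1).
\]
The theorem follows.\qed

\section{The sieve and the random unit}\label{sec:sieve}

\begin{situation}\label{sit}
Fix a number field $K$, a $\Z$-basis of $\OK$, a number $0<\delta<1$, a number $w$
that is large in terms of $K$, and the following data:
\begin{itemize}
\item a finite set $\cL\subset\OK$ and a cube $Q=c+[-1,1)^{n_K}$ with $c\in\OK$;
\item non-zero $W_0,W_1\in\OK$ such that $W=W_0W_1$ is divisible by every prime ideal
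that has norm $\le w$ or divides a difference of two distinct elements of $\cL$;
\item $x_0\in\OK$ such that $x_0+W_0\ell$ is coprime to $W$ for all $\ell\in\cL$;
\item multiplicatively independent $u_1,\dots,u_r\in\OK$, congruent to $1$ modulo
$W_1$, all of whose prime factors divide $W$.
\end{itemize}
Let $N$ be an integer that is large in terms of all of these. Put $X=N^{n_K}$ and
$L=\lfloor\sqrt{\log X}\rfloor$. Identify $G=\OK/2N\OK$ with $\OK\cap NQ$. Let
\[
 v=u_1^{a_1}\cdots u_r^{a_r},\qquad s=(v-1)/W_1,
\]
where the $a_j$ are independent and uniform in $\{0,\dots,L-1\}$.
\end{situation}

Write $x_\ell(y)=x_0+W_0\ell+Wy$. The definitions are arranged so that
\begin{equation}\label{eq:pattern}
 x_\ell(y+\ell s)=(x_0+Wy)+W_0v\,\ell .
\end{equation}
The distribution of $v$ modulo the primes not dividing $W$ will be controlled by
\[
 \mathfrak r=\sum_{\idp\nmid W}\frac1{\Nrm\idp\cdot\log\ord_\idp(u_1)}\in(0,\infty],
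\]
where $\ord$ denotes the multiplicative order.

\subsection{The Brun--Hooley weights}
Put $z=X^\delta$. For $j\ge1$ let $P_j$ be the set of $\idp\nmid W$ with
$z^{2^{-j}}<\Nrm\idp\le z^{2^{1-j}}$. Since $w$ is large, Mertens' theorem gives
$\sum_{\idp\in P_j}1/\Nrm\idp\le1$. Let $\mathfrak D_j$ be the set of products of at
most $2j$ distinct members of $P_j$. With $\mu$ the M\"obius function, put
\[
 \beta_j(x)=\sum_{\idd\in\mathfrak D_j,\ \idd\mid x}\mu(\idd),\qquad
 b_j=\sum_{\idd\in\mathfrak D_j}\frac{\mu(\idd)}{\Nrm\idd},\qquad
 V_j=\prod_{\idp\in P_j}\Bigl(1-\frac1{\Nrm\idp}\Bigr).
\]
We have $V_j\ge1/4$. Bonferroni's inequalities give $\beta_j\ge0$ and
$V_j\le b_j\le V_j+1/(2j+1)!$. In particular $\prod b_j\le2\prod V_j$. Define
\[
 \nu^{(j_0)}_\ell(y)=\prod_{j\ge j_0}\frac{\beta_j(x_\ell(y))}{b_j}
 \quad(y\in\OK\cap NQ),\qquad \nu=\nu^{(1)}.
\]
This is a divisor sum of level $z^{\chi(j_0)}$, where
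$\chi(j_0)=\sum_{j\ge j_0}j2^{2-j}$. Note that $\chi(1)=8$ and $\chi(j_0)\to0$.

The element $x_\ell(y)$ is non-zero and has norm $\le X^2$. So it has at most
$2^{j+1}/\delta$ prime factors in $P_j$, and $\beta_j(x_\ell(y))$ is bounded in terms
of $j$ and $\delta$. Consequently
\begin{equation}\label{eq:dominate}
 \nu_\ell\le\Delta(j_0,\delta)\,\nu_\ell^{(j_0)},
\end{equation}
with a constant that does not depend on $K$ or on the other data.

Given a set $\cP$ of prime elements, put $f_\ell(y)=\prod_jb_j^{-1}$ if
$x_\ell(y)\in\cP$, $\Nrm x_\ell(y)>z$, and $y$ has distance $\ge\sqrt N$ from the
boundary of $NQ$. Otherwise put $f_\ell(y)=0$. Then $0\le f_\ell\le\nu_\ell$.

Suppose that $\cP$ contains a proportion $\ge\alpha$ of the primes among the
$x_\ell(y)$, $y\in\OK\cap NQ$. The two extra restrictions remove $o(X/\log X)$
elements. By \eqref{eq:Mertens}, \eqref{eq:Mitsui} and $\prod b_j\le2\prod V_j$, we get
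\begin{equation}\label{eq:density}
 \E f_\ell\ge(\tfrac12e^\gamma-o(1))\,\delta\alpha\ge\delta\alpha/2 .
\end{equation}

\subsection{The linear forms condition}

\begin{proposition}\label{prop:LF}
Let $M\ge1$ and $\eps>0$, and suppose $\delta M\chi(j_0)\le1/2$. Assume that $r$ is
large in terms of $M$, that $\mathfrak r$ is small in terms of $M,\eps$, and that $w$
is large in terms of $K,M,\eps$. Then $\nu^{(j_0)}$ satisfies $\LF(M,\eps)$ for all
large $N$.
\end{proposition}

\begin{proof}
The shifts $\mathbf c_a\cdot\mathbf s$ have size $N^{o(1)}$, and the weights are
$N^{o(1)}$ by the divisor bound. So we may ignore reduction modulo $2N$, at a cost of
$o(1)$. Fix $\mathbf s$, and put $x_a=x_{\ell_a}(y+\mathbf c_a\cdot\mathbf s)$. The
differences $\Theta_{aa'}=x_a-x_{a'}$ do not depend on $y$.

Expand the divisor sums. A system of conditions $\idd_a\mid x_a$ is either inconsistent
or defines one class of $y$ modulo the least common multiple $\idd$ of the $\idd_a$.
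Here $\Nrm\idd\le X^{1/2}$. By \eqref{eq:lattice}, such a class has density
$(1+O(X^{-1/(2n_K)}))/\Nrm\idd$ in $NQ$. The errors sum to
$X^{-1/(2n_K)}(\log X)^{O(1)}$. Hence the average over $y$ is
\[
 \prod_{j\ge j_0}\frac{\Sigma_j}{b_j^{M'}}+o(1),\qquad
 \Sigma_j=\sum_{\substack{\idd_1,\dots,\idd_{M'}\in\mathfrak D_j\\ \text{consistent}}}
 \frac{\prod_a\mu(\idd_a)}{\Nrm(\operatorname{lcm}_a\idd_a)} .
\]

The terms with pairwise coprime $\idd_a$ are the same in $\Sigma_j$ and in $b_j^{M'}$.
Consider those in which $\idp$ divides both $\idd_a$ and $\idd_{a'}$. Since
$\sum_{P_j}1/\Nrm\idp\le1$, their absolute values sum to $O_M(\Nrm\idp^{-2})$ in
$b_j^{M'}$ and to $O_M(\Nrm\idp^{-1})$ in $\Sigma_j$. They occur in $\Sigma_j$ only if
$\idp\mid\Theta_{aa'}$. As $b_j\ge1/4$, the product differs from $1$ by at most
\[
 \exp\Bigl(C_1\sum_{\Nrm\idp>w}\Nrm\idp^{-2}+C_1\sum_{a<a'}\sigma(\Theta_{aa'})\Bigr)-1,
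 \qquad
 \sigma(\Theta)=\sum_{\substack{\idp\mid\Theta,\ \idp\nmid W\\ \Nrm\idp\le z}}
 \frac1{\Nrm\idp},
\]
where $C_1=C_1(M)$. Put $C=C_1M^2$. By H\"older's inequality it suffices to prove, for
each $\Theta=\Theta_{aa'}$, that
\begin{equation}\label{eq:moment}
 \E_{\mathbf s}e^{C\sigma(\Theta)}\le1+e^C\mathfrak r+o(1).
\end{equation}

Up to an additive constant, $\Theta$ equals
$W_0(\mathbf c_a-\mathbf c_{a'})\cdot\mathbf v$, where $\mathbf v$ consists of
independent copies of $v$. Some copy has a non-zero coefficient, and the prime factors
of this coefficient divide $W$. Condition on the other copies. We find that $\Theta=0$
has probability $\le L^{-r}$. We also find that, for $\idd$ coprime to $W$, the event
$\idd\mid\Theta$ has probability $\le1/\ord_\idd(u_1)+1/L$.

The event $\Theta=0$ contributes $O(L^{-r}(\log X)^C)$, which is $o(1)$ if $r>2C$. If
$\Theta\ne0$, it has $O(L)$ prime factors, so those of norm $>\log X$ contribute $o(1)$
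to $\sigma(\Theta)$. For the others use $e^{C/\Nrm\idp}\le1+C'/\Nrm\idp$ with $C'=e^C$.
Up to $o(1)$ and a factor $1+o(1)$, the left-hand side of \eqref{eq:moment} is then at
most
\[
 1+\sum_{\idd\ne(1)}\frac{C'^{\,\omega(\idd)}}{\Nrm\idd\cdot\ord_\idd(u_1)}
 +\frac1L\prod_{\Nrm\idp\le\log X}\Bigl(1+\frac{C'}{\Nrm\idp}\Bigr).
\]
Here $\idd$ is squarefree and coprime to $W$, and has $\omega(\idd)$ prime factors. The
last term is $o(1)$.

In the sum, single out a prime $\idp\mid\idd$ for which $o_\idp=\ord_\idp(u_1)$ is
largest. The reciprocal norms of the primes $\mathfrak q\nmid W$ with
$o_{\mathfrak q}\le o_\idp$ sum to at most $\mathfrak r\log o_\idp$. So if
$C'\mathfrak r\le1/2$, the sum is at most
\[
 C'\sum_{\idp\nmid W}\frac{o_\idp^{\,C'\mathfrak r-1}}{\Nrm\idp}
 \le C'\sum_{\idp\nmid W}\frac1{\Nrm\idp\cdot\log o_\idp}=C'\mathfrak r .\qedhere
\]
\end{proof}

\section{Simultaneous prime values}\label{sec:proof}

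Fix $k\ge2$. Put $q=k-1$, $M_0=M(2^q)$ and $\delta=1/(16M_0)$. For each $m\ge1$ choose
$j_m$ such that $\delta M(m+2^q)\chi(j_m)\le1/2$.

\subsection{Passage to the limit}
Let $A$ be a countably infinite abelian group with a F{\o}lner sequence $(\Phi_b)$.
Exhaust $A^k$ by increasing sets $\Gamma_D$ with $|\Gamma_D|=D$.

\begin{proposition}\label{prop:limit}
Suppose that for each large $D$ we are given a number field $K$, distinct
$e_1,\dots,e_k\in\OK$, an additive map $\iota_D\colon A\to\OK$, and a set $\cP$ of
prime elements. Put $\pi_D(n_1,\dots,n_k)=\sum e_i\iota_D(n_i)$. Suppose that we are
also given an instance of Situation \ref{sit} with $\cL=\pi_D(\Gamma_D)$. All these data
may depend on $D$. Assume:
\begin{enumerate}
\item[(i)] each non-zero element of $A$ lies in $\ker\iota_D$ for only finitely many
$D$;
\item[(ii)] for each $m$ and all large $D$, the families $\nu$ and $\nu^{(j_m)}$
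satisfy $\LF(M_0,1/D)$ and $\LF(M(m+2^q),1/D)$ respectively;
\item[(iii)] $\E f_\ell\ge\alpha_0$ for all $\ell\in\cL$, with $\alpha_0>0$ independent
of $D$.
\end{enumerate}
Then there is $d\in\bigcup_b\Phi_b$ such that, for infinitely many $D$, the set $\cP$
contains a pattern
\[
 x+W_0v\,\iota_D(d)\,e_i\qquad(1\le i\le k),
\]
where $x\in\OK$ and $v$ is a product of non-negative powers of $u_1,\dots,u_r$.
\end{proposition}

\begin{proof}
Take a non-principal ultrafilter on the indices $D$. Let $\Gamma$ be the quotient of
$A^k$ by the subgroup of elements killed by $\pi_D$ for almost all $D$. By (i), the $k$
coordinate maps $A\to\Gamma$ have injective differences.

A finite set $Z\subset\Gamma$ is identified by $\pi_D$ with a subset of $\cL$ for almost
all $D$. Put $f^1_\ell=f_\ell$ and $f^0_\ell=\nu_\ell-f_\ell$, and define
\[
 \lambda_Z(\xi)=\lim_D\ \E_{y,s}\prod_{\ell\in Z}f_\ell^{\xi_\ell}(y+\ell s)
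 \qquad(\xi\in\{0,1\}^Z).
\]
We check Definition \ref{def:process}. Condition (1) follows from (ii) and
\eqref{eq:dominate}. Condition (2) is (iii). Since $f^0_\ell+f^1_\ell=\nu_\ell$,
condition (3) is Proposition \ref{prop:long} with $\nu^\flat=\nu^{(j_m)}$ and
$\Delta=\Delta(j_m,\delta)$. Here it matters that $\Delta$, and therefore $H$, does not
depend on $D$.

Theorem \ref{thm:recurrence} now gives $d\in\bigcup\Phi_b$ with the following property.
For almost all $D$ there are $y,s$ and labels $\ell_i=\ell_0+e_i\iota_D(d)$ with
$\prod_if_{\ell_i}(y+\ell_is)>0$. Lift $y$ to $\OK$ so that $y+\ell_1s\in NQ$. This
point is far from the boundary, so all $y+\ell_is$ lie in $NQ$. Now use
\eqref{eq:pattern}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $F^{(D)}$ be the product of all monic polynomials in $\Z[T]$ of degree between $1$
and $D$ with coefficients in $[-D,D]$. We show that one of the $F^{(D)}$ can serve as
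$F_k$.

Suppose not. For each $D$ take a counterexample $(K,S,\theta,e_1,\dots,e_k)$ to the
quantitative assertion. After multiplying the $e_i$ by a unit of $R$, we may assume that
they lie in $\OK$. Every factor of $F^{(D)}$ takes a unit value at $\theta$. This has
three consequences.
\begin{itemize}
\item Every $\idp$ of norm $\le D$ lies in $S$, because it divides
$\theta^{\Nrm\idp}-\theta$.
\item The rank $r$ of $R^\times$ tends to infinity with $D$. Indeed, either
$n_K>\sqrt{\log D}$, or $S$ contains all prime ideals above the rational primes
$p\le e^{\sqrt{\log D}}$.
\item A fixed non-zero $P\in\Z[T]$ does not vanish at $\theta$ once $D$ is large.
Otherwise the minimal polynomial of $\theta$ would be one of the finitely many monic
divisors of $P$, and would divide $F^{(D)}$.
\end{itemize}
Let $A=\Z[T]$ and $\iota_D(P)=P(\theta)$. Then (i) of Proposition \ref{prop:limit}
holds. The sets
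\[
 \Phi_b=\{T^b+c_{b-1}T^{b-1}+\dots+c_0:\ |c_j|\le b\}
\]
form a F{\o}lner sequence in $A$.

We set up Situation \ref{sit} for a fixed large $D$. Choose $u\in\OK\cap R^\times$, not a
root of unity and divisible by every prime in $S$. Put
\[
 W_0=u,\qquad W_1=u^h-1,\qquad u_1=u^h .
\]
Given $w$, Lemma \ref{lem:Romanov} provides $h$ such that $W$ has all the required prime
factors and $\mathfrak r$ is as small as we please.

Complete $u_1$ to $r$ multiplicatively independent elements of $R^\times$. Multiplying
by powers of $u$ and then raising to powers, we arrange that they lie in $\OK$ and are
congruent to $1$ modulo $W_1$. The prime factors of $W_1$ lie outside $S$, so they have
norm $>D\ge|\cL|$. Hence $x_0$ exists by the Chinese Remainder Theorem. Take the centre
$c$ of $Q$ to be a large rational integer. Then all conjugates of $x_\ell(y)$ have size
$\asymp N$, so each ideal is generated by $O(1)$ of these elements.

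Since $r\to\infty$, Proposition \ref{prop:LF} lets us choose $w$ and $h$ for each $D$ so
that (ii) holds whenever $N$ is large enough in terms of $D$.

Call a prime ideal $\idp\notin S$ \emph{good} if $\idp R=(t+e_1)R$ for some $t\in R$
with all $t+e_i$ prime. By assumption there is a sequence $X'\to\infty$ along which the
number of good ideals of norm $\le X'$ is $o(X'/\log X')$. Let $\cP$ be the set of prime
elements of $\OK$ that generate neither a good ideal nor a member of $S$. Choose $X'$
large in this sequence, and choose $N$ with $N^{n_K}\asymp X'$ such that all $x_\ell(y)$
have norm $\le X'$. By \eqref{eq:Mitsui}, for each $\ell$ the set $\cP$ contains at least
half of the primes among the $x_\ell(y)$. By \eqref{eq:density}, (iii) holds with
$\alpha_0=\delta/4$.

Proposition \ref{prop:limit} yields a monic polynomial $d$ and arbitrarily large $D$ for
which $\cP$ contains $x+u'e_1,\dots,x+u'e_k$, where $u'=W_0v\,d(\theta)$. For large $D$
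the polynomial $d$ divides $F^{(D)}$, so $u'\in R^\times$. With $t=x/u'$, all $t+e_i$ are
prime in $R$. Thus $x+u'e_1\in\cP$ generates a good ideal, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:dense}}
We may assume $k\ge2$. Deleting finitely many elements does not change the density, so
it suffices to find one pattern. Suppose that no $B$ works.

Take $A=\Z$ and $\Phi_b=\{1,\dots,b\}$, and let $\iota_D$ be the inclusion. In Situation
\ref{sit}, take $c=0$, $W_0=w!$ and $W_1=1$, and let $u_1,\dots,u_r$ be the first $r=D$
rational primes. By Lemma \ref{lem:Romanov}(1), $\mathfrak r\to0$ as $w\to\infty$. So
Proposition \ref{prop:LF} lets us choose $w=w(D)\ge u_r$ such that (ii) holds for large
$N$.

Let $\cP$ be a counterexample for $B=w$. By the pigeonhole principle and
\eqref{eq:Mitsui}, there are a class $x_0$ coprime to $W$ and arbitrarily large $N$ such
that, for every $\ell$, the set $\cP$ contains a proportion $\ge\alpha/2$ of the primes
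among the $x_\ell(y)$. (Here changing $\ell$ only translates $y$ by a bounded amount.)
So (iii) holds with $\alpha_0=\delta\alpha/4$.

Proposition \ref{prop:limit} gives a fixed $d\ge1$ and some $D\ge d$ for which $\cP$
contains a pattern with common difference $w!\,vd$. This integer is $w$-smooth, a
contradiction.\qed

\appendix
\section{Recollections from algebraic number theory}

\subsection{Counting results}
Let $c_K$ be the residue of $\zeta_K$ at $1$ and let $\gamma$ be Euler's constant.
Mertens' theorem for number fields \cite{Rosen} states that
\begin{equation}\label{eq:Mertens}
 \prod_{\Nrm\idp\le z}(1-1/\Nrm\idp)^{-1}\sim e^\gamma c_K\log z .
\end{equation}

Fix a convex body $\Omega\subset K\otimes\R$, a non-zero $W\in\OK$ and a class $a$
coprime to $W$. By Mitsui's theorem \cite{Mitsui} (see also \cite[\S6]{Kai}), the
proportion of prime elements among the $x\in\OK\cap N\Omega$ with $x\equiv a\bmod W$ is
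\begin{equation}\label{eq:Mitsui}
 \frac{1+o(1)}{c_K\log(N^{n_K})}\prod_{\idp\mid W}(1-1/\Nrm\idp)^{-1}
 \qquad(N\to\infty).
\end{equation}

Every non-zero ideal $\idd$ has a $\Z$-basis of vectors of length
$O_K(\Nrm\idd^{1/n_K})$ \cite[Proposition 3.1]{Kai}. Tiling by the corresponding
parallelepiped shows that, if $\Nrm\idd\le N^{n_K}$, the density of a class modulo $\idd$
in a cube of side $2N$ is
\begin{equation}\label{eq:lattice}
 \bigl(1+O_K(\Nrm\idd^{1/n_K}/N)\bigr)/\Nrm\idd .
\end{equation}

\subsection{Multiplicative orders}
Part (1) below is a standard estimate of the type introduced by Romanoff
\cite{Romanoff}. Part (2) is needed because the congruence $v\equiv1\bmod W_1$ can
lower the order of $v$ modulo other primes.

\begin{lemma}\label{lem:Romanov}
Let $u\in\OK$ be neither zero nor a root of unity.
\begin{enumerate}
\item The series
$\sum_{\idp\nmid u(u-1)}\Nrm\idp^{-1}(\log\ord_\idp u)^{-1/3}$ converges.
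\item For every $\kappa>0$ and $h_0\ge1$ there is a positive multiple $h$ of $h_0$ with
\[
 \sum_{\idp\nmid u(u^h-1)}\frac1{\Nrm\idp\cdot\log\ord_\idp(u^h)}\le\kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_d$ be the sum of $1/\Nrm\idp$ over the primes with $\ord_\idp u=d$. These primes
divide $u^d-1$, so there are $O(d)$ of them. Their norms are $\equiv1\bmod d$, and each
norm occurs at most $n_K$ times. Hence $a_d\ll(\log2d)/d$.

Only $O(t^2)$ primes have order $\le t$, so $\sum_{d\le t}a_d\ll\log\log t$ for
$t\ge10$. Summing over the ranges $2^i\le\log d<2^{i+1}$ proves (1).

For (2), take $h=(y!)^j$ with $y\ge h_0$ large. The sum in question is
\[
 \sum_{d\nmid h}\frac{a_d}{\log(d/\gcd(d,h))}.
\]
Write $d=d_1d_2$, where $d_1$ is $y$-smooth and $d_2$ has no prime factor $\le y$. Then
$d/\gcd(d,h)\ge d_2$. We distinguish three ranges.

The terms with $d_2>1$ and $\log d\le(\log d_2)^3$ contribute at most
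$\sum_{d>y}a_d(\log d)^{-1/3}$. By (1) this tends to $0$ as $y\to\infty$.

Suppose $d_2>1$ and $\log d>(\log d_2)^3$. Then $\log d_1\ge\frac12(\log d_2)^3$. With
$\sigma=1/\log y$ we have $d_1^\sigma\ge d_2$ and $\log d_1\le d_1^\sigma/\sigma$. So
$a_d\ll\sigma^{-1}d_1^{2\sigma-1}d_2^{-2}$, and these terms contribute
\[
 \ll\frac{\log y}y\prod_{p\le y}(1-p^{2\sigma-1})^{-1}\ll\frac{(\log y)^{O(1)}}y .
\]

Both bounds are uniform in $j$. Fix $y$ so that they total at most $\kappa/2$. The
remaining $d$ are $y$-smooth and do not divide $h$. As $\sum a_d$ converges over the
$y$-smooth integers, their contribution tends to $0$ as $j\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.
\bibitem{Austin} T. Austin, \emph{Deducing the multidimensional Szemer\'edi theorem from an infinitary removal lemma}, J. Anal. Math. 111 (2010).
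\bibitem{CHLPT} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack and L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{Chung} F. R. K. Chung, \emph{Subgraphs of a hypercube containing no small even cycles}, J. Graph Theory 16 (1992).
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).
\bibitem{Dickson} L. E. Dickson, \emph{A new extension of Dirichlet's theorem on prime numbers}, Messenger of Math. 33 (1904).
\bibitem{ES} G. Elek and B. Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. 231 (2012).
\bibitem{FH} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory 81 (2000).
\bibitem{GSa} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.
\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).
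\bibitem{GTlinear} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{GS} R. Gross and J. H. Smith, \emph{A generalization of a conjecture of Hardy and Littlewood to algebraic number fields}, Rocky Mountain J. Math. 30 (2000).
\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio numerorum' III}, Acta Math. 44 (1923).
\bibitem{Kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.
\bibitem{Maynard} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. 181 (2015).
\bibitem{Mitsui} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. 26 (1956).
\bibitem{Romanoff} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. 109 (1934).
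\bibitem{Rosen} M. Rosen, \emph{A generalization of Mertens' theorem}, J. Ramanujan Math. Soc. 14 (1999).
\bibitem{SS} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\mathbb F_q[T]$}, Ann. of Math. 196 (2022).
\bibitem{Shao} X. Shao, \emph{Narrow arithmetic progressions in the primes}, Int. Math. Res. Not. (2017).
\bibitem{Solymosi} J. Solymosi, \emph{A note on a question of Erd\H{o}s and Graham}, Combin. Probab. Comput. 13 (2004).
\bibitem{Tao} T. Tao, \emph{A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma}, J. Anal. Math. 103 (2007).
\bibitem{TZ} T. Tao and T. Ziegler, \emph{Narrow progressions in the primes}, in: Analytic Number Theory, Springer, 2015.
\end{thebibliography}
\end{document}
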